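# The Hawking mass near infinity: a sharp bound, its maximizers, and uniqueness of large area-constrained Willmore spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two conjectures of Eichmair, Koerber, Metzger and Schulze on asymptotically Schwarzschild 3-manifolds. Outside a compact set, the canonical area-constrained Willmore spheres are the only large area-constrained Willmore surfaces with non-negative Hawking mass, and they uniquely maximize the Hawking mass for their area. We also treat arbitrary asymptotically flat ends with non-negative scalar curvature and positive mass. There, every closed surface outside a compact set has Hawking mass at most the ADM mass, with equality only in Schwarzschild. Unless the end contains a Euclidean half-space, maximizers exist for every large area.

## 1. Introduction

An *asymptotically flat end* is a smooth metric $g$ on $\{x\in\mathbb R^3:|x|\ge1\}$ with integrable scalar curvature $R$ such that, for some $\Lambda$ and $\tau\in(\frac12,1)$,
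$$|g-\bar g|+|x|\,|\partial g|+|x|^2|\partial^2g|\le\Lambda|x|^{-\tau}.\tag{1.1}$$
Bars denote Euclidean quantities, and $m$ is the ADM mass. The end is *asymptotic to Schwarzschild* if $g=(1+\frac m{2|x|})^4\bar g+\sigma$ with $\partial_J\sigma=O(|x|^{-2-|J|})$ for $|J|\le4$.

A *surface* $\Sigma$ is smooth, closed and immersed. It need not be connected or embedded, and its topology is arbitrary. Define
$$4\pi\lambda^2=|\Sigma|,\qquad \rho=\min_\Sigma|x|,\qquad W=\frac1{16\pi}\int_\Sigma H^2,\qquad m_H=\frac\lambda2(1-W).$$
Critical points of the Hawking mass $m_H$ with fixed area are called *area-constrained Willmore surfaces*. For some $\kappa\in\mathbb R$ they satisfy
$$\Delta H+\big(|\mathring h|^2+\operatorname{Ric}(\nu,\nu)+\kappa\big)H=0.\tag{1.2}$$

### Previous results

Lamm, Metzger and Schulze [LMS] constructed a foliation by solutions of (1.2) in small perturbations of Schwarzschild. Koerber [K] showed that its leaves maximize $m_H$ among nearly centered spheres. The strongest existence and uniqueness results so far are the following, which we use. In both, $g$ is asymptotic to Schwarzschild with $m>0$.

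**(K1)** (Eichmair–Koerber [EK1, EK2]; see [EKMS, Theorem 1].) Suppose that
$$x^j\partial_j(|x|^2R)\le0\quad\text{outside a compact set.}\tag{1.3}$$
There is a family of area-constrained Willmore spheres $\Sigma_\lambda$, one for each large area radius $\lambda$, that sweeps out a neighborhood of infinity. Every sequence of area-constrained Willmore spheres not in this family, with $m_H\ge0$ and $\rho,\lambda\to\infty$, satisfies $\rho/\lambda\to0$.

**(K2)** (Eichmair–Koerber–Metzger–Schulze [EKMS, Theorem 3].) If $R\ge-o(|x|^{-4})$, there is no sequence of area-constrained Willmore spheres with $m_H\ge0$, $\rho\to\infty$, $\rho/\lambda\to0$ and $\log\lambda=o(\rho)$.

After Corollary 5 of [EKMS], the authors make two conjectures. The first is that uniqueness holds with no relation between $\rho$ and $\lambda$, as in the theorem of Qing and Tian [QT] for constant mean curvature spheres. The second is that $\Sigma_\lambda$ maximizes $m_H$ among all spheres of the same area with large $\rho$. They note that both are open even in exact Schwarzschild.

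In general asymptotically flat manifolds with $R\ge0$, Huisken and Ilmanen [HI] proved $m_H\le m$ for connected *outward-minimizing* surfaces. Without that hypothesis, Miao [Mi] proved $\operatorname{cap}(\Sigma)(1-\sqrt W)\le m$ for exteriors of simple topology. By [BM], the left side is at most $m_H$ when $W\le1$.

Wei [We] obtained area-constrained Willmore minimizers under additional conditions. I know of no previous construction of area-constrained Willmore spheres that exhaust an end not asymptotic to Schwarzschild.

### New results

Our first theorem proves both conjectures, for arbitrary surfaces.

**Theorem A.** *Let $g$ be asymptotic to Schwarzschild with $m>0$ and assume (1.3). There are $\rho_0,\lambda_0$ such that every surface $\Sigma$ with $\rho\ge\rho_0$ and $\lambda\ge\lambda_0$ satisfies the following.*

1. *If $\Sigma$ solves (1.2) and $m_H(\Sigma)\ge0$, then $\Sigma=\Sigma_\lambda$.*
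2. *$m_H(\Sigma)\le m_H(\Sigma_\lambda)$, with equality only if $\Sigma=\Sigma_\lambda$.*

In the next two theorems, $g$ is any asymptotically flat end with $m>0$ and $R\ge0$ outside a compact set.

**Theorem B.** *There is $\rho_0$ such that every surface with $\rho\ge\rho_0$ satisfies*
$$m_H(\Sigma)\le m.$$
*If equality holds, then $\Sigma$ is an embedded sphere whose exterior is isometric to the exterior of a sphere of symmetry in Schwarzschild.*

**Theorem C.** *Suppose that the end contains no closed region isometric to a Euclidean half-space. Let $r$ be large and set*
$$\mu(\lambda)=\sup\{m_H(\Sigma):\rho(\Sigma)\ge r,\ |\Sigma|=4\pi\lambda^2\}.\tag{1.4}$$
*For all large $\lambda$ the supremum is attained. Every maximizer is an embedded area-constrained Willmore sphere with $H>0$ that encloses the origin. As $\lambda\to\infty$, the maximizers satisfy $\rho\to\infty$, and $\mu(\lambda)$ is non-decreasing with limit $m$.*

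Theorem B fails without a lower bound on $\rho$, even in Schwarzschild [EK1, §1]. It also fails without $R\ge0$ [EK2].

Euclidean half-spaces occur in the examples of Carlotto and Schoen [CS]. They do not occur under the Regge–Teitelboim parity condition (Remark 5.2). Theorem C therefore applies in the setting where Laurain conjectured a Willmore foliation; see [EK1, §1]. We do not claim that the maximizers are unique or form a foliation in this generality.

### Method

There are two main steps. In Section 3, a flux argument shows that solutions of (1.2) with $m_H\ge0$ and large $\rho$ have $H>0$, however large $\lambda/\rho$ is. In Section 4, a spinor inequality shows that almost maximizing surfaces leave every compact set unless there is a half-space. Together with Geroch's monotonicity formula, these steps show that $\mu$ is monotone. This turns an asymptotic bound into the sharp one. The last idea is modeled on Bray's use of the isoperimetric profile [Br].

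**Notation.** $B_t(p)$ is a Euclidean ball and $S_t=\partial B_t(0)$. "Inside" and "outside" refer to the components of $\mathbb R^3\setminus\Sigma$. The normal $\nu$ points outward, $\gamma$ is the induced metric, and $G=\operatorname{Ric}-\frac12Rg$. For a sphere, the Gauss equation gives
$$16\pi(W-1)=2\int|\mathring h|^2+4\int G(\nu,\nu).\tag{1.5}$$
Since $m=-\frac1{8\pi}\lim_{t\to\infty}\int_{S_t}G(x,\nu)$ by [MT], it follows that $m_H(S_t)\to m$.

## 2. Surfaces with non-negative Hawking mass

In this section and in Theorem 3.1, constants depend on $g$ only through $\Lambda$ and $\tau$. Accordingly, the metric may vary along sequences, subject to (1.1).

For $p\in\mathbb R^3$ put $z=x-p$ and $s=|z|_{g(x)}$. On $\Sigma$, put $y_p=g(z,\nu)/s^2$.

**Lemma 2.1.** *If $W\le1$ and $\rho$ is large, then:*

(a) *$|\Sigma\cap B_t(p)|\le\big(\pi+C\rho^{-\tau}+C\|H\|_{L^2(\Sigma\cap B_{2t}(p))}\big)t^2\le Ct^2$ for all $p$ and $t$.*

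(b) *If $p\in\Sigma$ and $\int_{\Sigma\cap B_t(p)}H^2\le8\pi$, then $|\Sigma\cap B_t(p)|\ge ct^2$.*

(c) *$\Sigma$ is connected and embedded, and $\int(y_p-H/4)^2\le C|p|^{-\tau}$ for $p\in\Sigma$.*

(d) *$1-W\le C(\lambda+\rho)^{-\tau}$.*

*Proof.* We adapt Simon's monotonicity formula [S]. We have $\nabla z=\mathrm{Id}+O(|x|^{-1-\tau}s)$. Hence the divergence of $z/\max(s,t)^2$ along $\Sigma$ is $2t^{-2}$ where $s<t$ and $2y_p^2$ where $s>t$, up to $O(|x|^{-1-\tau}/s)$. The first variation formula gives
$$\frac{|\{s<t\}|}{t^2}+\int_{s\ge t}\Big(y_p-\frac H4\Big)^2=\frac1{16}\int_{s\ge t}H^2+\frac1{2t^2}\int_{s<t}Hg(z,\nu)+O(e_p),\tag{2.1}$$
where $e_p=\int|x|^{-1-\tau}|x-p|^{-1}$.

Let $\Theta=\sup_{p,t}t^{-2}|\Sigma\cap B_t(p)|$, which is finite. Decomposing dyadically around $0$ and $p$ gives $e_p\le C\Theta\max(\rho,|p|)^{-\tau}$. So (2.1) yields $\Theta\le C+C\Theta^{1/2}+C\Theta\rho^{-\tau}$. Thus $\Theta\le C$, and (a) follows.

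If $p\in\Sigma$ has multiplicity $k$, letting $t\to0$ gives
$$\pi k+\int(y_p-H/4)^2=\pi W+O(|p|^{-\tau}).\tag{2.2}$$
Hence $k=1$. Applied to each component, (2.2) shows that there is only one. This proves (c). Subtracting (2.1) from (2.2) gives (b). For (d), take $p$ farthest from the origin; then $|p|\ge c(\lambda+\rho)$ by (a). ∎

**Lemma 2.2.** *Let $\Sigma_i$ be as in Lemma 2.1. Let $p_i\in\Sigma_i$ and $t_i>0$ satisfy $\rho_i+t_i\to\infty$, and put $\hat\Sigma_i=t_i^{-1}(\Sigma_i-p_i)$.*

(a) *If $t_i/\lambda_i\to0$, a subsequence of $\hat\Sigma_i$ converges locally in Hausdorff distance to a plane.*

(b) *If $t_i=\lambda_i$, a subsequence converges in Hausdorff distance to a unit sphere, and $\int_{\Sigma_i}(|H|-2/\lambda_i)^2\to0$.*

*Proof.* Pass to a subsequence such that $\hat\Sigma_i$ has a local Hausdorff limit $Z$ and a varifold limit $V$. We may assume that the rescaled origins converge to $o\in\mathbb R^3\cup\{\infty\}$. Points of $\hat\Sigma_i$ away from $o$ correspond to points with $|x|\to\infty$. At such points the rescaled metrics converge to $\bar g$ in $C^1$.

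By Lemma 2.1(a), $\|V\|\le C\mathcal H^2$ and $\operatorname{diam}\Sigma_i\ge c\lambda_i$. Since $\Sigma_i$ is connected, $Z$ has no isolated points. By Lemma 2.1(b) and $W\le1$, the relatively open set $Z\setminus\operatorname{spt}\|V\|$ is finite, hence empty.

By Lemma 2.1(c), if $q,q'\in Z\setminus\{o\}$, then
$$\frac{(x-q)\cdot\nu}{|x-q|^2}=\frac{(x-q')\cdot\nu}{|x-q'|^2}$$
for every $(x,\nu^\perp)\in\operatorname{spt}V$ with $x\notin\{q,q',o\}$. Fix $(x,\nu)$ and vary $q$. We find that $Z$ lies in a plane or round sphere $P$ through $x$ with normal $\nu$. Since $Z$ has positive area, $P$ does not depend on $(x,\nu)$. Thus $V$ is the varifold of $P$ with a bounded density $\theta$.

Let $X$ be a vector field tangent to $P$ and compactly supported away from $o$. Then $\|g(X,\nu)\|_{L^2(\hat\Sigma_i)}\to0$, so
$$\int_P\theta\operatorname{div}_PX=\lim\int_{\hat\Sigma_i}Hg(X,\nu)=0.$$
Hence $\theta$ is constant and $Z=P$.

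In case (a), $Z$ is unbounded, so it is a plane. In case (b), $V$ has finite mass, so $Z$ is a sphere, of radius $\ell$ say. The convergence is global by connectedness. If $q_i\in\hat\Sigma_i$ converge to $q\ne o$, then $|y_{q_i}|\to1/(2\ell)$ in $L^2$ away from $q$. Using two different points $q$ and Lemma 2.1(c), we get $\int_{\hat\Sigma_i}(|H|-2/\ell)^2\to0$. Since $|\hat\Sigma_i|=4\pi$ and $W\to1$, we have $\ell=1$. ∎

We use two known results.

* **Reifenberg's theorem** [Re]. Suppose that a closed set is within $\delta t$ of a plane, in Hausdorff distance, in every ball $B_t(p)$ centered on the set with $t\le t_0$. If $\delta$ is small, then the part of the set in $B_{t/4}(p)$ lies in a topological disc contained in the part in $B_t(p)$.
* **The De Lellis–Müller estimates** [DM]. A sphere in $\mathbb R^3$ with area $4\pi$ and $\|\mathring{\bar h}\|_{L^2}$ small has a parametrization $F$ with $F^*\bar g=e^{2w}\gamma_{S^2}$ such that, for some $\xi\in\mathbb R^3$,
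$$\|\bar h-\bar\gamma\|_{L^2}+\|F-\xi-\mathrm{id}\|_{W^{2,2}}+\|w\|_{L^\infty}\le C\|\mathring{\bar h}\|_{L^2}.$$

**Proposition 2.3.** *For every small $\delta>0$ there are $\eta,\rho_1>0$ such that every surface with $W\le1$ and $\rho\ge\rho_1$ has the following properties.*

(a) *$\Sigma$ is an embedded sphere and $\int|h-\lambda^{-1}\gamma|^2\le\delta$. It has a parametrization $F$ with $\frac12\lambda^2\gamma_{S^2}\le F^*\bar g\le2\lambda^2\gamma_{S^2}$ and $\|\lambda^{-1}(F-\xi)-\mathrm{id}\|_{W^{2,2}}\le\delta$ for some $\xi$.*

(b) *For $p\in\Sigma$ and $t\le\eta\lambda$ there is a unit vector $n$ such that, in $B_t(p)$, the surface is within Hausdorff distance $\delta t$ of $p+n^\perp$. The cap $\{x\in B_t(p):(x-p)\cdot n>\delta t\}$ lies outside $\Sigma$, and the opposite cap lies inside.*

(c) *If $B_t(q)$ lies outside $\Sigma$, then so does some ball $B_{2t}(q')$ with $|q-q'|\le2t$.*

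*Proof.* The Hausdorff estimate in (b) follows from Lemma 2.2(a) by contradiction.

(a) Consider a sequence with $\rho_i\to\infty$, rescaled by $\lambda_i$. It subconverges to a unit sphere, and Reifenberg's theorem applies at all scales below a fixed one. A loop in $\hat\Sigma_i$ projects to a loop in the unit sphere, which bounds a disc. Triangulate this disc finely, and move its interior vertices to nearby points of $\hat\Sigma_i$. Then fill in the edges and faces inside Reifenberg discs. This contracts the loop in $\hat\Sigma_i$. So $\Sigma_i$ is a sphere for large $i$.

Now (1.5) and Lemma 2.1(a) give $\int|\mathring h|^2\le C\rho^{-\tau}$. Since $|h-\bar h|\le C(|x|^{-\tau}|h|+|x|^{-1-\tau})$, the De Lellis–Müller estimates give (a). They also show that, for any $\epsilon>0$ and $\rho$ large,
$$B_{(1-\epsilon)\lambda}(\xi)\subset\text{inside of }\Sigma\subset B_{(1+\epsilon)\lambda}(\xi).\tag{2.3}$$

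(b) Take $\eta\ll\delta$ and $\epsilon\ll\delta\eta$. For $t\in[\eta\lambda/2,\eta\lambda]$, the claim about the caps follows from (2.3). It passes from $t$ to $t/2$. Indeed, the two planes make an angle $O(\delta)$, so each smaller cap meets the corresponding larger one, and both avoid $\Sigma$.

(c) If $\operatorname{dist}(q,\Sigma)\ge2t$, take $q'=q$. If $10t>\eta\lambda$, move $q$ by $2t$ away from $\xi$ and use (2.3). Otherwise apply (b) in $B_{10t}(p)$, where $p\in\Sigma$ is nearest to $q$. Since $B_t(q)$ misses the inner cap, $(q-p)\cdot n\ge(1-10\delta)t$. Take $q'=q+2tn$. ∎

## 3. Mean convexity and uniqueness

The next theorem needs no assumption on $m$, on the sign of $R$, or on $\lambda$.

**Theorem 3.1.** *Every solution of (1.2) with $m_H\ge0$ and $\rho$ large satisfies $H>0$ and*
$$|\kappa|\lambda^2\le C\lambda^{-\tau},\qquad\int\Big(|\nabla\log H|^2+\tfrac12|\mathring h|^2+\tfrac12R\Big)\le C\lambda^{-\tau}.\tag{3.1}$$

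*Proof.* It suffices to prove this along a subsequence of an arbitrary sequence with $\rho\to\infty$. We omit the index and put $d=\min(|x|,\lambda)$. By Proposition 2.3, $\int|h-\lambda^{-1}\gamma|^2\to0$.

**Step 1: a conservation law.** We use the divergence form of the equation, an idea due to Rivière [Ri]. For a tangent orthonormal frame $e_1,e_2$ let
$$T_j=(e_jH)\,\nu-H\mathring h_{jk}e_k-\kappa e_j.$$
The Codazzi equation gives $\operatorname{div}\mathring h=\frac12\nabla H+\operatorname{Ric}(\nu)^\top$. Therefore
$$\operatorname{div}T=(\Delta H+|\mathring h|^2H+\kappa H)\nu-H\operatorname{Ric}(\nu)^\top=-H\operatorname{Ric}(\nu).$$
For every vector field $X$, it follows that
$$\int g(\nabla_{e_j}X,T_j)=\int H\operatorname{Ric}(\nu,X).\tag{3.2}$$

Take $X=x-p$, where $p\in\Sigma$ is nearest to the origin. On $\Sigma$ we have $|X|\le Cd$ and $\nabla X=\mathrm{Id}+L$, where $|L|\le Cd|x|^{-1-\tau}$ and $|\nabla L|\le C|x|^{-1-\tau}$. Also $g(e_j,T_j)=-2\kappa$. Integrating the term containing $\nabla H$ by parts, we obtain
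$$|\kappa|\lambda^2\le C\int|H|\,|x|^{-1-\tau}(1+d|h|).\tag{3.3}$$
By Cauchy–Schwarz, $|\kappa|\lambda^2\le C\rho^{-\tau}\to0$.

**Step 2: curvature estimates.** Suppose that $x\in\Sigma$, $K\ge2/d(x)$, and $|h|\le2K$ on $\Sigma\cap B_{1/K}(x)$. After rescaling by $K$, the surface near $x$ is a graph of bounded $C^{1,1}$ norm over a disc of definite size. There, (1.2) is a linear equation for $H$ with Lipschitz coefficients and bounded potential. Interior estimates bound $H$ in $C^{1,\alpha}$ by its supremum. Schauder estimates then bound the graph in $C^{2,\alpha}$. Since $h-\lambda^{-1}\gamma\to0$ in $L^2$, we get $|h-\lambda^{-1}\gamma|(x)=o(K)$.

If $\max d|h|\ge2$, apply this at a maximum point with $K=|h|(x)$. This gives $dK\le\sqrt2+o(1)$, a contradiction. So $d|h|<2$, and we may take $K=2/d(x)$ at every point. Thus, uniformly,
$$d\,|h-\lambda^{-1}\gamma|\to0,\qquad d^2\big(|\mathring h|^2+|\operatorname{Ric}|+|\kappa|\big)\to0.\tag{3.4}$$
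In particular, for every $c>0$,
$$\lambda H\to2\quad\text{and}\quad\lambda^2\nabla H\to0\qquad\text{on }\Sigma\cap\{|x|\ge c\lambda\}.\tag{3.5}$$
If $\rho/\lambda$ is bounded below, go to Step 5. In Steps 3 and 4 we assume $\rho/\lambda\to0$, so that $|x|\le3\lambda$ on $\Sigma$.

**Step 3: planar limits.** Let $\rho\le t=o(\lambda)$. By Lemma 2.2 and Step 2, $t^{-1}\Sigma$ subconverges in $C^2_{\rm loc}(\mathbb R^3\setminus\{0\})$ to a plane $P$ at distance $\lim\rho/t$ from the origin. The multiplicity is one by Lemma 2.1(a). By (1.2) and (3.4), any locally bounded sequence of constant multiples of $H$ subconverges in $C^1_{\rm loc}$ to a harmonic function $v$ on $P\setminus\{0\}$.

Fix $\beta=(1-\tau)/2$, so that $\beta<\tau$ and $\beta+\tau<1$. Fourier expansion gives the following Liouville property.

> **(L)** If $|v|\le C(|x|^\beta+|x|^{-\beta})$, then $v$ is constant when $0\notin P$, and $v=b_0+b\log|x|$ when $0\in P$.

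The planar limits also give, by contradiction, constants $c_0,C_0>0$ with the following property. For $2\rho\le t\le c_0\lambda$, the set $\Sigma\cap\{t\le|x|\le2t\}$ has intrinsic diameter at most $C_0t$. Likewise, $\Sigma\cap\{|x|\le2\rho\}$ has intrinsic diameter at most $C_0\rho$. Choose $\epsilon>0$ with $e^{C_0\epsilon}=2^\beta$.

**Step 4: eventually $|x|\,|\nabla H|<\epsilon H$ on $\Sigma$.** Suppose not. Let $x_*$ be a point where this fails with $s=|x_*|$ maximal. By (3.5), $s=o(\lambda)$. On $\{|x|>s\}$ we have $H>0$ and $|\nabla\log H|<\epsilon/|x|$. Integrating over dyadic annuli and using (3.5), we get
$$C^{-1}\Big(\frac{|x|}{|x'|}\Big)^\beta\le\frac{H(x)}{H(x')}\le C\Big(\frac{|x'|}{|x|}\Big)^\beta\qquad\text{for }2s\le|x|\le|x'|.\tag{3.6}$$
Let $A=\max_{|x|=2s}H>0$. We claim that
$$|H|\le CA(s/|x|)^\beta\qquad\text{for }|x|\le2s.\tag{3.7}$$

Let $x'$ maximize $|x|^\beta|H|$ on $\Sigma\cap\{|x|\le2s\}$, and write the maximum as $NAs^\beta$. Suppose that $N\to\infty$. On $|x'|^{-1}\Sigma$, the function $H/H(x')$ is bounded in absolute value by $\max(|x|^{-\beta},CN^{-1}|x|^\beta)$, by (3.6). Its limit is a nonzero harmonic function with $|v|\le|x|^{-\beta}$. This contradicts (L) and proves (3.7).

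By (3.6) and (3.7), $H/A$ converges on $s^{-1}\Sigma$ to a function $v$ as in (L), with $\max_{|x|=2}v=1$. We show that $b=0$ when $0\in P$.

Let $n$ be the limit of $\nu$, regarded as a constant vector. Let $\chi$ be a fixed smooth function of $|x|/s$ that vanishes for $|x|\le2s$ and equals $1$ for $|x|\ge3s$. On $\{|x|\ge2s\}$, (3.5) and (3.6) give $H\ge c|x|\lambda^{-2}$. Hence, on this set,
$$T_j=(e_jH)\nu+o(H/|x|),\qquad|T|\le CH/|x|.$$
Insert $X=\chi n$ in (3.2). Since $\nabla n=O(|x|^{-1-\tau})$ and $\beta<\tau$, we find
$$\int g(\nabla\chi,\nabla H)\,g(n,\nu)=o(A)+O\Big(\int_{|x|\ge2s}H|x|^{-2-\tau}\Big)=o(A)+O(As^{-\tau}).$$
After division by $A$, the left side converges to $2\pi b$. So $b=0$.

In both cases $v\equiv1$. The $C^1$ convergence near $|x|=1$ now contradicts the choice of $x_*$.

**Step 5: conclusion.** By (3.5) and Steps 3 and 4,
$$0<H\le C\lambda^{-1}(\lambda/d)^\beta.$$
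Since $\beta+\tau<1$, (3.3) and Lemma 2.1(a) give $|\kappa|\lambda^2\le C\lambda^{-\tau}$. Following [LMS], divide (1.2) by $H$:
$$\Delta\log H+|\nabla\log H|^2+|\mathring h|^2+\operatorname{Ric}(\nu,\nu)+\kappa=0.\tag{3.8}$$
Integrating and using (1.5), we see that the integral in (3.1) equals $4\pi(1-W)-4\pi\kappa\lambda^2$. Lemma 2.1(d) finishes the proof. ∎

We can now remove the logarithmic hypothesis from (K2).

**Theorem 3.2.** *Let $g$ be asymptotic to Schwarzschild with $m>0$ and $R\ge-o(|x|^{-4})$. There is no sequence of solutions of (1.2) with $m_H\ge0$, $\rho\to\infty$ and $\rho/\lambda\to0$.*

*Proof.* Such surfaces are eventually embedded spheres. By (3.1) and Lemma 2.1(a),
$$\mathcal E:=\int\big(|\nabla\log H|^2+|\mathring h|^2\big)\le C\lambda^{-\tau}+o(\rho^{-2}).$$
Let $p\in\Sigma$ have $|p|=\rho$. The surfaces $\rho^{-1}\Sigma$ subconverge to a plane at distance $1$ from the origin. Hence, on $\Sigma\cap B_{\rho/2}(p)$,
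$$\operatorname{Ric}(\nu,\nu)=m|x|^{-3}\big(1-3|x|^{-2}(x\cdot\bar\nu)^2\big)+O(|x|^{-4})\le-c\rho^{-3}.$$
Test (3.8) with a standard cutoff function supported in this ball. We obtain
$$c\rho^{-1}\le C\big(\mathcal E^{1/2}+\mathcal E+|\kappa|\rho^2\big)\le C\lambda^{-\tau/2}+o(\rho^{-1}).$$
So $\rho\ge c\lambda^{\tau/2}$. In particular $\log\lambda=o(\rho)$, which contradicts (K2). ∎

**Proof of Theorem A(1).** Otherwise there are counterexamples with $\rho,\lambda\to\infty$. They are embedded spheres by Proposition 2.3, and $\rho/\lambda\to0$ by (K1). This contradicts Theorem 3.2. ∎

*Remark.* We quote (K1) with the four derivatives assumed in [EKMS]. The part of it that excludes $\rho/\lambda\to\infty$ is stated in [EK1] with five. That part is not needed for Theorem A(2), since maximizers enclose the origin.

## 4. Almost maximizing surfaces

From now on $m>0$ and $R\ge0$ near infinity. Fix $r_0$ such that $R\ge0$ and $\Delta_g|x|^{-2}>0$ on $\{|x|\ge r_0\}$, and such that $S_{r_0}$ has $H>0$ and $m_H>0$.

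The next result combines Witten's argument [Wi] with Bär's eigenvalue estimate, as in Herzlich [He]. The conformal weight on the boundary is in the spirit of Hijazi and Montiel [HM].

**Proposition 4.1.** *Let $\Omega\subset\{|x|\ge r_0\}$ be a closed connected neighborhood of infinity, bounded by disjoint embedded spheres $\Gamma$ with $m_H(\Gamma)>0$. There is a smooth spinor $\psi$ on $\Omega$ with $|\psi|-1\in L^6$ and*
$$\int_\Omega|\nabla\psi|^2+\sum_\Gamma\frac{m_H(\Gamma)}{2\lambda(\Gamma)}\int_\Gamma|H|\,|\psi|^2\le4\pi m.\tag{4.1}$$

*Proof.* Let $\mathbb H$ be the completion, in the norm $\|\nabla\varphi\|_{L^2}$, of the smooth spinors on $\Omega$ with bounded support. By the Kato and Sobolev inequalities, $\mathbb H\subset L^6$. Let $\psi_0$ vanish near $\partial\Omega$ and be a constant unit spinor near infinity. For $\psi\in\psi_0+\mathbb H$, Witten's formula with boundary [He, BC] reads
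$$4\pi m=\int_\Omega\Big(|\nabla\psi|^2+\frac R4|\psi|^2-|D\psi|^2\Big)+\int_{\partial\Omega}\Big(\langle\mathcal D\psi,\psi\rangle-\frac H2|\psi|^2\Big).\tag{4.2}$$
For $\psi\in\mathbb H$ it holds with left side $0$. Here $D$ and $\mathcal D$ are the Dirac operators of $\Omega$ and $\partial\Omega$.

On the boundary, write $\psi=\psi_++\psi_-$ according to the eigenvalues $\pm1$ of Clifford multiplication by $i\nu$. The operator $\mathcal D$ interchanges the two summands. Prescribing either summand is a local elliptic boundary condition for $D$; see [BB].

*The boundary condition.* For $0\le W<1$ we have $W(1+\frac{1-W}2)^2<1$. So on each $\Gamma$ there is a constant $b>0$ such that
$$f=\tfrac12\sqrt{(1+m_H/\lambda)^2H^2+b}\qquad\text{satisfies}\qquad\int_\Gamma f^2=4\pi.$$
By Bär's inequality [Ba], the Dirac eigenvalues of a 2-sphere of area $4\pi$ have absolute value at least $1$. Apply this to $f^2\gamma$, whose Dirac operator maps $f^{-1/2}\varphi$ to $f^{-3/2}\mathcal D\varphi$. We get
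$$\int_\Gamma f^{-1}|\mathcal D\varphi|^2\ge\int_\Gamma f|\varphi|^2$$
for all $\varphi$. In particular, $\mathcal D$ is invertible. We impose the boundary condition
$$\mathcal D\psi_+=f\psi_-.\tag{4.3}$$
It implies $\int f|\psi_-|^2\ge\int f|\psi_+|^2$. Hence
$$\int_\Gamma\langle\mathcal D\psi,\psi\rangle=2\int_\Gamma f|\psi_-|^2\ge\int_\Gamma f|\psi|^2\ge\frac12\Big(1+\frac{m_H}\lambda\Big)\int_\Gamma|H|\,|\psi|^2.\tag{4.4}$$
So it suffices to find $\psi\in\psi_0+\mathbb H$ with $D\psi=0$ and (4.3).

*Solvability.* First consider $\mathcal A_0\varphi=(D\varphi,\varphi_+)$ as a map $\mathbb H\to L^2(\Omega)\oplus H^{1/2}_+(\partial\Omega)$. By (4.2),
$$\|\varphi\|_{\mathbb H}\le C\big(\|\mathcal A_0\varphi\|+\|\varphi\|_{L^2(\partial\Omega)}\big).$$
The trace map into $L^2(\partial\Omega)$ is compact. So $\mathcal A_0$ has closed range and finite-dimensional kernel.

To see that $\mathcal A_0$ is onto, suppose that $\zeta\in L^2$ is orthogonal to $D\varphi$ whenever $\varphi_+=0$. By elliptic regularity, $\zeta$ is smooth up to the boundary, $D\zeta=0$, and $\zeta_-=0$. The one-form $X\mapsto\langle iX\cdot\zeta,\zeta\rangle$ is divergence-free and integrable. So its flux $\int_{\partial\Omega}|\zeta_+|^2$ vanishes, and $\zeta=0$ on $\partial\Omega$. Applying (4.2) to cutoffs of $\zeta$ gives $\nabla\zeta=0$, so $\zeta=0$. Since the trace map is onto, so is $\mathcal A_0$.

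The operator $\mathcal A\varphi=(D\varphi,\ \varphi_+-\mathcal D^{-1}(f\varphi_-))$ is a compact perturbation of $\mathcal A_0$. It is therefore Fredholm of non-negative index. It is injective by (4.2) and (4.4), so it is an isomorphism. Solve $\mathcal A\varphi=(-D\psi_0,0)$ and put $\psi=\psi_0+\varphi$. By (4.3), $\psi_+$ has one more derivative than $\psi_-$, so $\psi$ is smooth by bootstrapping. ∎

**Proposition 4.2.** *Let $r\ge2r_0$ be large, depending only on $\Lambda$ and $\tau$. Let $\Sigma_i$ be surfaces with $\rho_i\ge r$, $\lambda_i\to\infty$ and $\liminf m_H(\Sigma_i)\ge m$. Then:*

(a) *$m_H(\Sigma_i)\to m$.*

(b) *$\Sigma_i$ encloses the origin for large $i$.*

(c) *Every limit $p$ of points $p_i\in\Sigma_i$ lies on the boundary of a closed region isometric to a Euclidean half-space.*

*Proof.* Choose $r$ so that Proposition 2.3 applies with a small universal $\delta$. Let $\Omega_i$ be the part of $\{|x|\ge r_0\}$ on or outside $\Sigma_i$. Its boundary is $\Sigma_i$ or $\Sigma_i\cup S_{r_0}$. Take $\psi_i$ from Proposition 4.1, and put
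$$u_i=|\psi_i|,\qquad E_i=\int_{\Omega_i}|\nabla\psi_i|^2\le4\pi m.$$
If $S_{r_0}\subset\partial\Omega_i$, extend $u_i$ from the annulus $\{r_0\le|x|\le2r_0\}$ to $B_{r_0}(0)$ with comparable Dirichlet energy. In either case, $u_i$ is locally Lipschitz on the whole outside of $\Sigma_i$, with Euclidean Dirichlet energy at most $CE_i$.

(a) By Lemma 2.2(b), $\Sigma_i$ is within $o(\lambda_i)$ of a round sphere of radius $\lambda_i$. By (2.3), it encloses the center $\xi_i$ of this sphere. For $\omega\in S^2$, let $q_i(\omega)$ be the last point of $\Sigma_i$ on the ray from $\xi_i$ in direction $\omega$. Integrating along rays and using Cauchy–Schwarz,
$$\int_{S^2}|u_i(q_i(\omega))-1|^2\,d\omega\le CE_i/\lambda_i\to0.$$
For fixed $\epsilon>0$, the set $\Sigma_i\cap\{u_i\ge1-\epsilon\}$ therefore projects onto a subset of $S^2$ of measure $4\pi-o(1)$. So its area is at least $(4\pi-o(1))\lambda_i^2$. This holds for both $\bar g$ and $g$, because $\int_{\Sigma_i}|x|^{-\tau}=o(\lambda_i^2)$.

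By Lemma 2.2(b), it follows that $\int_{\Sigma_i}|H|u_i^2\ge(8\pi-o(1))\lambda_i$. So (4.1) gives
$$E_i+(4\pi-o(1))\,m_H(\Sigma_i)+c\int_{S_{r_0}\cap\partial\Omega_i}u_i^2\le4\pi m.$$
This proves (a). It also shows that $E_i$ and the last integral tend to $0$.

(b) Let $B$ be a ball of radius $t$ outside $\Sigma_i$. Iterating Proposition 2.3(c) gives a chain of balls outside $\Sigma_i$ with radii $2^kt$, where consecutive balls overlap in a definite fraction of their volume. By the Poincaré inequality, consecutive averages of $u_i$ differ by at most $C(2^{-k}E_i/t)^{1/2}$. These averages tend to $1$ as $k\to\infty$. Hence
$$\Big|\frac1{|B|}\int_Bu_i-1\Big|\le C(E_i/t)^{1/2}.\tag{4.5}$$
Suppose that (b) fails along a subsequence. Then $E_i\to0$ and $\int_{S_{r_0}}u_i^2\to0$ force $u_i\to0$ in $L^2(\{r_0\le|x|\le2r_0\})$. This contradicts (4.5).

(c) By Lemmas 2.2(b) and 2.1(a), $H\to0$ in $L^2$ on compact sets. By Allard's compactness theorem [A], $\Sigma_i$ subconverges to a $g$-stationary integral varifold $\Sigma_\infty$. By Lemma 2.1(b), the supports converge locally in Hausdorff distance. By Lemma 2.1(a),
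$$|\Sigma_\infty\cap B_t(q)|\le(\pi+Cr^{-\tau})t^2\qquad\text{for all }q,t.\tag{4.6}$$
So the density is everywhere close to $1$. By Allard's regularity theorem, $\Sigma_\infty$ is a smooth properly embedded minimal surface through $p$.

Proposition 2.3(b) passes to the limit at all scales. By Reifenberg's theorem, $\Sigma_\infty$ is connected and simply connected. One component $U$ of its complement contains the outer caps, and compact subsets of $U$ eventually lie outside $\Sigma_i$. By (4.5) and $E_i\to0$, the spinors $\psi_i$ subconverge on $U$ to a parallel unit spinor. Thus $\operatorname{Ric}=0$ on $\overline U$, and $\overline U$ is flat.

The Gauss and Codazzi equations of $\Sigma_\infty$ are now the Euclidean ones. So $\Sigma_\infty$ admits a complete minimal isometric immersion into $\mathbb R^3$ with the same second fundamental form. It is simply connected with Gauss curvature $K\le0$. Hence the boundary length of a geodesic disc $D_t$ has derivative $2\pi+\int_{D_t}|K|$. So (4.6) gives $\int|K|\le Cr^{-\tau}<4\pi$. A complete minimal surface in $\mathbb R^3$ with this property is a plane [O].

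Thus $\partial U$ is totally geodesic. The double of $\overline U$ is a complete flat manifold. It has cubic volume growth because it contains the chain of overlapping caps. Therefore it is $\mathbb R^3$, and $\overline U$ is a half-space. ∎

## 5. Maximizers

Let $r\ge2r_0$ be so large that Propositions 2.3 and 4.2 and Theorem 3.1 apply whenever $\rho\ge r$. This depends only on $\Lambda$ and $\tau$. Define $\mu$ by (1.4).

**Proposition 5.1.** *Suppose that no point with $r\le|x|\le2r$ lies on the boundary of a Euclidean half-space. There is $\lambda_0$ such that $\mu(\lambda)$ is attained for every $\lambda>\lambda_0$. Every maximizer is an embedded sphere that solves (1.2), has $H>0$, and encloses the origin. Moreover, $\mu$ is non-decreasing on $(\lambda_0,\infty)$ and tends to $m$.*

*Proof.* Coordinate spheres and Proposition 4.2(a) show that $\mu(\lambda)\to m$. By Proposition 4.2(b) and (c), there are $\lambda_0$ and $\epsilon_0\in(0,m)$ with the following property:

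> **(∗)** If $\rho\ge r$, $\lambda\ge\lambda_0$ and $m_H\ge m-\epsilon_0$, then $\Sigma$ encloses the origin and $\rho>2r$.

Increase $\lambda_0$ so that $\mu>m-\epsilon_0$ on $[\lambda_0,\infty)$.

*Weak competitors.* Call $F\in W^{2,2}\cap W^{1,\infty}(S^2,\mathbb R^3)$ a *weak immersion* if $F^*\bar g\ge c\gamma_{S^2}$ almost everywhere for some $c>0$. By the Poincaré inequality, $dF$ has vanishing mean oscillation. So mollifications of $F$ are uniformly nondegenerate smooth immersions. They converge in $W^{2,2}$, and their areas and Willmore energies converge. Since $\operatorname{div}_\Sigma x=2+O(r^{-\tau})$, small dilations restore the area exactly. Thus every weak immersion into $\{|x|>r\}$ with area $4\pi\lambda^2$ has $m_H\le\mu(\lambda)$.

*Compactness.* Fix $\lambda>\lambda_0$. Let $\mu^*\ge\mu(\lambda)$ be the value at $\lambda$ of the upper semicontinuous envelope of $\mu$. Choose surfaces $\Sigma_j$ with $\rho_j\ge r$, $\lambda_j\to\lambda$ and $m_H(\Sigma_j)\to\mu^*$. By (∗), $\rho_j>2r$ for large $j$. By Lemma 2.1(d), $\rho_j$ is bounded.

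The parametrizations $F_j$ from Proposition 2.3(a) therefore subconverge to a weak immersion $F$ into $\{|x|\ge2r\}$. The convergence is weak in $W^{2,2}$, strong in $W^{1,2}$, and uniform. In particular, the areas converge.

The product of $H$ with the square root of the area density is affine in $\nabla^2F_j$. Its coefficients are bounded and, along a subsequence, converge almost everywhere. So this product converges weakly in $L^2$, and $m_H(F)\ge\mu^*$. It follows that
$$m_H(F)=\mu^*=\mu(\lambda).$$
In particular, $\mu$ is upper semicontinuous.

*Regularity.* The map $F$ minimizes $\int H^2$ among weak immersions of the same area into the open set $\{|x|>r\}$. Dilations show that the area constraint is nondegenerate. We now use the regularity theory of Mondino and Rivière [MR]; see also [F, Theorem 1.5], which covers the Lagrange multiplier. A weak immersion has a conformal reparametrization with conformal factor bounded above and below. If it is an area-constrained critical point of $\int H^2$, this reparametrization is a smooth immersion.

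So $\mu(\lambda)$ is attained. By (∗), every maximizer has $\rho>2r$, so it solves (1.2), and it encloses the origin. It is an embedded sphere with $H>0$ by Proposition 2.3 and Theorem 3.1.

*Monotonicity.* Since $H>0$, a maximizer can be evolved by smooth inverse mean curvature flow for a short time. The area increases, and Geroch's formula [G, HI] gives
$$\frac d{dt}m_H=\frac\lambda{32\pi}\int\big(2|\nabla\log H|^2+|\mathring h|^2+R\big)\ge0.\tag{5.1}$$
Let $\lambda_0<\lambda_1<\lambda_2$. By upper semicontinuity, $\mu$ has a largest maximum point in $[\lambda_1,\lambda_2]$. By (5.1), this point must be $\lambda_2$. Hence $\mu(\lambda_1)\le\mu(\lambda_2)$. ∎

**Proof of Theorem C.** Apply Proposition 5.1. The maximizers satisfy $\rho\to\infty$ by Proposition 4.2(c). ∎

**Proof of Theorem A(2).** Since $|x|^2R\to0$, (1.3) implies $R\ge0$ near infinity. The Ricci tensor vanishes nowhere near infinity, so the end contains no half-space. By Theorem C, maximizers exist for all large $\lambda$. Each solves (1.2) and has $m_H>0$ and large $\rho$. By Theorem A(1), each equals $\Sigma_\lambda$. ∎

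**Proof of Theorem B.** Choose $r$ as at the start of this section, but for the constant $\Lambda+1$. Let $\chi$ be a smooth convex function that vanishes on $(-\infty,(3r)^{-2}]$ and has $\chi'>0$ elsewhere. Put
$$\phi=1-\epsilon\chi(|x|^{-2}),\qquad g'=\phi^4g.$$
Then $g'=g$ on $\{|x|\ge3r\}$. On $\{r_0\le|x|<3r\}$ we have $\Delta_g\phi<0$, so $R_{g'}=\phi^{-5}(R\phi-8\Delta_g\phi)>0$. For small $\epsilon>0$, the metric $g'$ satisfies (1.1) with $\Lambda+1$ and the conditions imposed on $r_0$.

Since $g'$ is nowhere flat on $\{r\le|x|\le2r\}$, Proposition 5.1 applies to it. Thus $\mu_{g'}\le m$ on some interval $(\lambda_0,\infty)$.

Let $\rho_0>3r$, and let $\Sigma$ satisfy $\rho\ge\rho_0$ and $m_H\ge m$. Lemma 2.1(d) gives $m\le C\lambda\rho_0^{-\tau}$. So $\lambda>\lambda_0$ if $\rho_0$ is large. Therefore $m_H\le\mu_{g'}(\lambda)\le m$, which proves the inequality.

If $m_H(\Sigma)=m$, then $\Sigma$ is a maximizer for $g'$. So it is an embedded sphere with $H>0$ that encloses the origin. Its inverse mean curvature flow stays in $\{|x|\ge\rho_0\}$ and must have $m_H\equiv m$. By (5.1), the leaves are umbilic, have constant mean curvature, and lie in $\{R=0\}$.

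The metric on the region swept out is thus $ds^2+\lambda(s)^2\gamma_1$ for a fixed metric $\gamma_1$ of area $4\pi$. The equation $R=0$ forces $\gamma_1$ to be round. The equation $m_H=m$ gives $(\lambda')^2=1-2m/\lambda$. This is the Schwarzschild metric.

If this description holds for $s<s_*<\infty$, then the parallel surface at distance $s_*$ is an immersed sphere with $m_H=m$ and $\rho\ge\rho_0$. The same argument applies to it. So the description holds for all $s\ge0$. The leaves are embedded and nested, and they cover the exterior of $\Sigma$ because every exterior point lies on a normal geodesic. ∎

**Remark 5.2.** The Regge–Teitelboim condition implies $\operatorname{Ric}(x)-\operatorname{Ric}(-x)=O(|x|^{-3-\tau})$. Suppose that such an end contains a half-space $U$. Its parallel frame converges at infinity at rate $|x|^{-\tau}$, so $\partial U$ lies within $O(|x|^{1-\tau})$ of a plane through the origin. Hence $U\cup(-U)$ covers $S_t$ up to a set of area $O(t^{2-\tau})$. It follows that
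$$\int_{S_t}G(x,\nu)=O(t^{-\tau}+t^{1-2\tau}),$$
so $m=0$. Theorem C therefore applies to every Regge–Teitelboim end with $R\ge0$ and $m>0$.
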